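\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcounter{mycount}
\newenvironment{romlist}{\begin{list}{\textup{(\roman{mycount})}}{\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\TT{\mathbb T}\def\EE{\mathbb E}\def\PP{\mathbb P}
\def\sA{\mathcal A}\def\sD{\mathcal D}\def\sE{\mathcal E}\def\sT{\mathcal T}
\def\b{\beta}\def\s{\sigma}\def\l{\lambda}\def\eps{\varepsilon}\def\L{\Lambda}
\def\dd{\,\mathrm d}
\def\emp{\mathsf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\avg}{avg}

\title{Metastability in the XY and Heisenberg models}
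\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider Langevin dynamics for a ferromagnet with continuous spins on $\ZZ^d$, $d\ge3$, at a fixed temperature. Break the rotation symmetry with a field and an anisotropy of small size $\eps$. With Ising spins, a phase that opposes the field is always metastable, and the logarithm of its lifetime has order $\eps^{-(d-1)}$.

We show that continuous spins obey a different law. For the XY model, at all but countably many subcritical temperatures, the fate of a phase is decided by the thermal average $U$ of the perturbation. At a strict local maximum of $U$ that is not global, the logarithm of the lifetime has order $\eps^{-(d-2)/2}$. At an unstable point of $U$ the lifetime is polynomial in $1/\eps$. In particular there is a sharp spinodal, located at the Stoner--Wohlfarth coercive field with thermally renormalized coefficients. The exponent $(d-2)/2$ also holds for all $O(n)$ models at low temperature. An isotropic magnet, diluted or not, cannot oppose a field for more than a polynomial time.
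\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Metastability for discrete and continuous spins}

Consider a ferromagnet that is prepared in one of its phases and then exposed to a weak perturbation favoring another. How long does the old phase survive? For the low temperature Ising model in a field $h$, Schonmann showed that the logarithm of the lifetime has order $h^{-(d-1)}$ \cite{Sch}. Schonmann and Shlosman found the constant in the plane \cite{SS}. Bodineau, Graham and Wouts proved the corresponding upper bound in all dimensions, and showed that diluting the edges can shorten the lifetime drastically \cite{BGW}.

These proofs rest on the monotonicity of the dynamics and on surface tension. When the spins can rotate, the dynamics is not monotone and the surface tension is zero \cite{FP}. The physical predictions change too. Stoner and Wohlfarth argued that a magnet resists an opposing field only through its anisotropy, and only up to a definite coercive field \cite{SW}. The anisotropy should be replaced by its thermal average \cite{CC}. Below the coercive field, reversal should be an activated process \cite{Brown,Langer}, with a barrier that collapses near the threshold \cite{UK}.

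The closest rigorous work that we know of treats mean-field models \cite{BM}, one-dimensional chains \cite{CS,COS}, or finite systems with vanishing noise \cite{BDW}. Sharp spinodals are classically obtained in the Kac limit of long-range forces \cite{PL}. In this paper we treat nearest neighbor models in infinite volume and at a fixed temperature. We identify the metastable phases, and we find the logarithm of their lifetime up to a constant factor.

\subsection{The $O(n)$ model}\label{sec:results}

Throughout, $d\ge3$ and $n\ge2$. Each site of $\ZZ^d$ carries a spin $\s_x$ in the unit sphere $S\subset\RR^n$. The XY model is the case $n=2$ and the Heisenberg model is the case $n=3$. Fix a smooth function $V:S\to\RR$. The formal Hamiltonian, with the temperature absorbed, is
\begin{equation}\label{ham}
H(\s)=-\b\sum_{\{x,y\}}J_{xy}\,\s_x\cdot\s_y-\eps\sum_xV(\s_x),
\end{equation}
where the first sum runs over nearest neighbor edges. We take $J\equiv1$, except where we speak of the \emph{dilute} model, in which the $J_{xy}\in[0,1]$ are i.i.d. The Langevin dynamics has generator $\sum_x(\Delta_x-\nabla_xH\cdot\nabla_x)$, with $\Delta_x,\nabla_x$ the Laplacian and gradient of $S$ acting on $\s_x$.

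Start the dynamics from a translation invariant law $\nu$, independent of $J$. Let $\l^\nu_t$ denote the law of $\s_0(t)$, averaged over $J$ in the dilute case. For probability measures on $S$, let $\dist(\l,\l')$ be the supremum of $\l(F)-\l'(F)$ over $1$-Lipschitz functions $F$. The \emph{lifetime} of $\l$ with tolerance $\eta>0$ is
\[
\sT_\eps(\l,\eta)=\sup_\nu\ \inf\{t\ge0:\dist(\l^\nu_t,\l)>\eta\}.
\]
An upper bound on $\sT_\eps$ thus applies to every initial law. A lower bound asserts that a long-lived state exists, which is the notion of metastability in \cite{PL,CCO}.

A \emph{phase} is an ergodic, translation invariant Gibbs measure for $\eps=0$ and $J\equiv1$. Consider the following property.
\begin{itemize}
\item[(P)] There is $m>0$ such that, for each $u\in S$, exactly one phase $\mu_u$ has mean spin $mu$. There are no other phases.
\end{itemize}
For the XY model let $\b_{\rm c}$ be the threshold for spontaneous magnetization, which is finite \cite{FSS}. Let $\mathcal N$ be the at most countable set of $\b$ at which the pressure is not differentiable. Fr\"ohlich and Pfister \cite{FP}, building on \cite{MMP}, proved that for $\b\notin\mathcal N$ the phases are exactly the rotations of the state obtained with a constant boundary condition. Hence
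\begin{center}
\emph{\textup{(P)} holds when $n=2$, $\b>\b_{\rm c}$ and $\b\notin\mathcal N$.}
\end{center}

Under (P), let $\l_u$ be the law of $\s_0$ under $\mu_u$, and define the \emph{renormalized potential}
\[
U(u)=\l_u(V),\qquad u\in S.
\]
For a rotation $g$ we have $U(gu)=\l_u(V\circ g)$, so $U$ is smooth. Call $u$ \emph{unstable} if $\nabla U(u)\ne0$, or if the Hessian of $U$ at $u$ has a positive eigenvalue.

Let $\mathfrak A$ be the set of antisymmetric $n\times n$ matrices of operator norm at most one. For $A\in\mathfrak A$ and $\psi\in C_c^\infty(\RR^d)$ define the droplet energy and the barrier
\begin{align*}
\sE_A(\psi)&=\int_{\RR^d}\Big[\frac\b2|\nabla\psi(y)|^2+U(u)-U(e^{\psi(y)A}u)\Big]\dd y,\\
\Gamma(u)&=\inf\Big\{\max_{0\le s\le1}\sE_A(s\psi):A\in\mathfrak A,\ \sE_A(\psi)<0\Big\}.
\end{align*}
If $U(u)<\max U$ then $\Gamma(u)<\infty$, as one sees by taking $\psi$ constant on a large ball.

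\begin{theorem}\label{thm:main}
Consider the XY model with $\b>\b_{\rm c}$ and $\b\notin\mathcal N$, or more generally any $n,\b$ for which \textup{(P)} holds. Let $u\in S$.
\begin{romlist}
\item Suppose that $u$ is a strict local maximum of $U$. For each $\eta>0$ there is $c>0$ such that for all small $\eps$,
\[
\sT_\eps(\l_u,\eta)\ge\exp\big(c\,\eps^{-(d-2)/2}\big).
\]
\item Suppose that $U(u)<\max U$ and let $\Gamma'>\Gamma(u)$. If $\eta$ is small enough, then for all small $\eps$,
\[
\sT_\eps(\l_u,\eta)\le\exp\big(\Gamma'\eps^{-(d-2)/2}\big).
\]
\item Suppose that $u$ is unstable. If $\eta$ is small enough, there are $c,C>0$ such that for all small $\eps$,
\[
c\,\eps^{-1}\le\sT_\eps(\l_u,\eta)\le C\eps^{-1-d/2}.
\]
\end{romlist}
\end{theorem}

The standard example is a magnet with an easy axis, along which a field is applied. For $n=2$ write $\s_x=(\cos\theta_x,\sin\theta_x)$. Let $e_1=(1,0)$ and $m_2=\mu_{e_1}(\cos2\theta_0)$.

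\begin{corollary}\label{cor:SW}
Consider the XY model with $\b>\b_{\rm c}$, $\b\notin\mathcal N$ and $V=h\cos\theta+\kappa\cos2\theta$, where $h>0$ and $\kappa\ge0$. Then $m_2>0$. Put
\[
h_{\rm c}=4\kappa\,m_2/m,
\]
and let $\eta$ be small enough.
\begin{romlist}
\item If $h<h_{\rm c}$ then $\log\sT_\eps(\l_{-e_1},\eta)$ has order $\eps^{-(d-2)/2}$ as $\eps\to0$.
\item If $h>h_{\rm c}$ then $\log\sT_\eps(\l_{-e_1},\eta)$ has order $\log(1/\eps)$.
\item When $d=3$, the barrier $\Gamma(-e_1)$ is $O(\sqrt{h_{\rm c}-h}\,)$ as $h\uparrow h_{\rm c}$.
\end{romlist}
\end{corollary}

For $n\ge3$, property (P) is expected throughout the ordered regime, but we do not know of a proof. At low temperature it can be avoided, by comparing the spins with the point mass $\delta_u$.

\begin{theorem}\label{thm:low}
Let $n\ge2$, and let $u$ be a strict local maximum of $V$ that is not global. For each small enough $\eta$ there is $\b_0$ such that, for every $\b\ge\b_0$, $\log\sT_\eps(\delta_u,\eta)$ has order $\eps^{-(d-2)/2}$ as $\eps\to0$.
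\end{theorem}

The decay of a phase can be described without any information on the Gibbs measures, and in the presence of dilution. Put
\[
D_AV(\s)=\frac{\mathrm d}{\mathrm ds}V(e^{sA}\s)\Big|_{s=0},\qquad
\bar\l^\nu_T=\frac1{T-1}\int_1^T\l^\nu_t\dd t.
\]

\begin{theorem}\label{thm:general}
Consider the dilute model with any $n\ge2$ and $\b>0$. For each $\eta>0$ there is $C$ such that the following hold for all small $\eps$ and all translation invariant $\nu$.
\begin{romlist}
\item If $T\ge C\eps^{-1-d/2}$ then $|\bar\l^\nu_T(D_AV)|\le\eta$ and $\bar\l^\nu_T(D_A^2V)\le\eta$ for all $A\in\mathfrak A$.
\item If $T\ge\exp(C\eps^{-(d-2)/2})$ then $\bar\l^\nu_T(V\circ g)\le\bar\l^\nu_T(V)+\eta$ for all $g\in SO(n)$.
\end{romlist}
\end{theorem}

For a pure field $V(\s)=\s\cdot e_1$, the generator $A$ of rotations in a plane containing $e_1$ gives $D_A^2V=-V$. So after a polynomial time the time-averaged magnetization along the field is at least $-\eta$, whatever the initial state. Ising-type metastability is absent from isotropic magnets.

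These results fall short of a full analogue of \cite{SS} in three ways. The constants in parts (i) and (ii) of Theorem~\ref{thm:main} do not match. The long-lived state in part (i) is a restricted ensemble, and we do not treat a quench from $\mu_u$ itself. Finally, we prove that the old phase is lost, but not that the system then converges to equilibrium.

\subsection{Heuristic}

All the phases $\mu_u$ have the same free energy when $\eps=0$. To first order, the perturbation lowers the free energy of $\mu_u$ by $\eps U(u)$ per site. The spins in a ball of radius $R$ can be turned gradually, each edge contributing order $R^{-2}$. Turning them from $u$ to $v$ therefore costs roughly
\[
R^{d-2}|v-u|^2-\eps R^d\,[U(v)-U(u)].
\]
The two terms balance when $R$ has order $\eps^{-1/2}$, where each has order $\eps^{-(d-2)/2}$. Unlike an Ising droplet, the critical droplet has a wall as thick as its radius.

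If $u$ is a strict local maximum of $U$, a gain is only possible for $v$ at a definite distance from $u$, so this barrier must be climbed. If $u$ is unstable, an arbitrarily small rotation of a large enough ball already lowers the free energy, and there is no barrier. An Ising spin cannot make a small rotation, which is why the Ising model has no such threshold.

\subsection{Outline of the paper}

Section~\ref{sec:prop} collects properties of the dynamics and recalls two consequences of reflection positivity.

Sections~\ref{sec:cg} and \ref{sec:restricted} contain the lower bound. In Section~\ref{sec:cg} we show that, under any measure with entropy $O(\eps)$ per site, a block of side comparable to $\eps^{-1/2}$ resembles a single phase. This is a two-block estimate in the spirit of \cite{GPV}, with Gaussian domination supplying the right scale. In Section~\ref{sec:restricted} we confine the blocks near $u$. A chessboard estimate shows that the confinement almost never acts, and Girsanov's theorem lets us remove it.

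Section~\ref{sec:rot} contains the upper bounds. As in \cite{HS}, the decay of the free energy makes the Fisher information small. We test this against slowly varying rotations. For infinitesimal rotations the result is a non-equilibrium version of Mermin's classical Bogoliubov inequality \cite{Mermin}. Finite rotations create the droplets. Section~\ref{sec:proofs} assembles the proofs.

\subsection{Notation}

The letters $C,c$ denote positive constants that can change from line to line. They never depend on $\eps$, on the size of the system or on the initial law. We write $\Ent(\cdot\,|\,\cdot)$ for relative entropy, $\|V\|$ for the supremum norm, and $\avg$ for a uniform average. For a finite set of sites $B$, let
\[
\emp_B=\avg_{x\in B}\delta_{\s_x},\qquad M_B=\avg_{x\in B}\s_x,\qquad V_B=\avg_{x\in B}V(\s_x).
\]
We will use that $\dist$ is jointly convex, is at most $2$, and bounds the distance between the means of its arguments.

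\section{Properties of the $O(n)$ model}\label{sec:prop}

\subsection{The dynamics on a torus}

With independent standard Brownian motions $\mathsf B_x$ in $\RR^n$, the dynamics solves the It\^o equations
\begin{equation}\label{sde}
\mathrm d\s_x=-\nabla_xH\dd t-(n-1)\s_x\dd t+\sqrt2\,(I-\s_x\s_x^{\mathsf T})\dd\mathsf B_x.
\end{equation}

\begin{lemma}\label{lem:speed}
Suppose that two $S$-valued processes $\s,\s'$ satisfy \eqref{sde} at each site of a finite set $\L$, with the same couplings and Brownian motions. If $x$ is at graph distance $j$ from the complement of $\L$, then
\[
\EE|\s_x(t)-\s'_x(t)|^2\le e^{Ct}\max_{y\in\L}\EE|\s_y(0)-\s'_y(0)|^2+4(Ct)^j/j!\,.
\]
\end{lemma}
\begin{proof}
Let $q_i(t)$ be the maximum of the left-hand side over the sites at distance at least $i$ from the complement, so that $q_0\le4$. The coefficients of \eqref{sde} are Lipschitz and of range one. It\^o's formula gives $q_i(t)\le q_1(0)+C\int_0^tq_{i-1}(s)\dd s$ for $i\ge1$. Iterate.
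\end{proof}

Let $\TT_k=(\ZZ/k\ZZ)^d$ and $N=k^d$. Let $\mu_k^{\eps,J}$ be the Gibbs measure of \eqref{ham} on $\TT_k$, and write $\mu_k$ for the case $\eps=0$, $J\equiv1$. Lemma~\ref{lem:speed} constructs the dynamics on $\ZZ^d$. It also shows that if initial laws on $\TT_k$ converge locally to $\nu$ as $k\to\infty$, then the laws at time $t$ converge locally too. We can therefore work on tori.

Given a translation invariant $\nu$, restrict it to $\{0,\dots,k-1\}^d$, regard the result as a measure on $\TT_k$, and average over shifts. This gives a measure $\nu^{(k)}$ that converges locally to $\nu$. If $\mu$ is a phase, the DLR equations show that
\begin{equation}\label{bdry}
\Ent(\mu^{(k)}\,|\,\mu_k)\le Ck^{d-1}.
\end{equation}

\subsection{Entropy and Fisher information}

Run the dynamics on $\TT_k$ from a shift invariant law. Given $J$, let $f_t$ be the density of $\s(t)$ with respect to $\mu_k^{\eps,J}$. It is smooth and positive for $t>0$, and
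\begin{equation}\label{debruijn}
\frac{\mathrm d}{\mathrm dt}\int f_t\log f_t\dd\mu_k^{\eps,J}=-\sum_x\int\frac{|\nabla_xf_t|^2}{f_t}\dd\mu_k^{\eps,J}.
\end{equation}

\begin{lemma}\label{lem:fisher}
Let $T\ge2$. Let $\PP$ be the joint law of $J$ and $\s(t)$, where $t$ is uniform on $[1,T]$. Let $f$ be the density of $\s$ given $J$ under $\PP$, with respect to $\mu_k^{\eps,J}$. Then $\EE|\nabla_x\log f|^2\le C/T$ for every $x$.
\end{lemma}
\begin{proof}
By Girsanov's theorem, the law of $\s(1)$ has entropy at most $CN$ relative to the law obtained by dropping $\nabla H$ from \eqref{sde}. The latter has density at most $C^N$ with respect to the uniform measure, and $|H|\le CN$. Hence $\int f_1\log f_1\dd\mu_k^{\eps,J}\le CN$. Now integrate \eqref{debruijn} over $[1,T]$, and use the convexity of $f\mapsto|\nabla f|^2/f$ and the shift invariance of $\PP$.
\end{proof}

\begin{lemma}\label{lem:slow}
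Let $\mu$ be a phase. Then $\dist(\l_t^\mu,\l_0^\mu)\le(2\|V\|\eps t)^{1/2}$.
\end{lemma}
\begin{proof}
Start from $\mu^{(k)}$. By \eqref{bdry} the initial entropy is at most $2\|V\|\eps N+Ck^{d-1}$. For smooth $F$ with $|\nabla F|\le1$,
\[
\frac{\mathrm d}{\mathrm dt}\EE F(\s_0(t))=-\EE[\nabla F(\s_0(t))\cdot\nabla_0\log f_t(\s(t))].
\]
Apply the Cauchy--Schwarz inequality and \eqref{debruijn}, and let $k\to\infty$.
\end{proof}

A measure is Gibbs as soon as its single-site conditional laws are the right ones \cite[Theorem 1.33]{Georgii}. We will also use that a translation invariant Gibbs measure for $\eps=0$ is a mixture of phases \cite[Chapter 14]{Georgii}.

\begin{lemma}\label{lem:gibbs}
If $\nu_k$ is shift invariant on $\TT_k$ and $\Ent(\nu_k|\mu_k)=o(N)$ as $k\to\infty$, then every local limit of $\nu_k$ is a mixture of phases.
\end{lemma}
\begin{proof}
Let $F$ be a continuous local function. Let $\tilde F$ be its conditional expectation under $\mu_k$ given all the spins except $\s_0$. Choose a set $I$ of at least $cN$ sites whose mutual distances exceed one and the range of $F$. Given the spins off $I$, the spins in $I$ are independent under $\mu_k$. By the chain rule, and the superadditivity of entropy relative to a product measure, their individual conditional entropies sum to at most $\Ent(\nu_k|\mu_k)$. Pinsker's inequality and shift invariance give $|\nu_k(F-\tilde F)|^2\le C\Ent(\nu_k|\mu_k)/N\to0$.
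\end{proof}

\subsection{Reflection positivity}

We need two classical inequalities. The first is Gaussian domination \cite{FSS}. If $k$ is even and $\xi:\TT_k\to\RR^n$ sums to zero, then
\begin{equation}\label{GD}
\mu_k\big[e^{\langle\xi,\s\rangle}\big]\le\exp\Big(\frac1{2\b}\langle\xi,(-\Delta)^{-1}\xi\rangle\Big),
\end{equation}
where $\Delta$ now denotes the graph Laplacian.

The second is the chessboard estimate \cite{FILS}. Let $k$ be a multiple of $2L$ and tile $\TT_k$ by cubes of side $L$, which we call \emph{blocks}. Let $\pi$ have density proportional to $\prod_B\Phi(\emp_B)$ with respect to $\mu_k$, for some bounded positive function $\Phi$. Then $\pi$ is reflection positive across the planes between blocks. So for each measurable $E\subset\RR^n$ and each block $B$,
\begin{equation}\label{chess}
\pi(M_B\in E)\le\pi(M_{B'}\in E\text{ for all blocks }B')^{L^d/N}.
\end{equation}

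\section{Coarse graining}\label{sec:cg}

\subsection{A two-block estimate}

\begin{lemma}\label{lem:two}
Let $\ell\le L$ be powers of two and let $k$ be a multiple of $2L$. Tile each block $B$ by cubes $Q$ of side $\ell$. For every probability measure $\nu$ on $S^{\TT_k}$,
\[
\nu\Big[\avg_B\avg_{Q\subset B}|M_Q-M_B|^2\Big]\le\frac C\b\Big(L^2\,\frac{\Ent(\nu|\mu_k)}N+\ell^{2-d}\Big),
\]
where $C$ depends only on $d$ and $n$. The same holds if both tilings are shifted.
\end{lemma}
\begin{proof}
Let $P$ be the orthogonal projection onto the $\RR^n$-valued functions that are constant on each $Q$ and sum to zero on each $B$. The left-hand side is $\nu(|P\s|^2)/N$. Put $G=\b^{-1}P(-\Delta)^{-1}P$.

If $\xi$ sums to zero on each cube of a tiling with side $i$, the Poincar\'e inequality on these cubes gives $\langle\xi,(-\Delta)^{-1}\xi\rangle\le Ci^2|\xi|^2$. Thus $\|G\|\le CL^2/\b$. The range of $P$ is the orthogonal sum, over $i=\ell,2\ell,\dots,L/2$, of the spaces of functions that are constant on cubes of side $i$ and sum to zero on cubes of side $2i$. These have dimension at most $nN/i^d$. Since $d\ge3$,
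\[
\Tr G\le\frac C\b\sum_i\frac N{i^d}\,i^2\le\frac C\b N\ell^{2-d}.
\]

Take $t=c\b/L^2$ such that $t\|G\|\le1/2$, and let $\xi$ be a standard Gaussian vector in the range of $P$. By \eqref{GD},
\[
\mu_k\big[e^{t|P\s|^2/2}\big]=\EE_\xi\,\mu_k\big[e^{\sqrt t\langle\xi,\s\rangle}\big]\le\det(I-tG)^{-1/2}\le e^{t\Tr G}.
\]
The entropy inequality gives $\frac t2\nu(|P\s|^2)\le\Ent(\nu|\mu_k)+t\Tr G$, as required.
\end{proof}

\subsection{Blocks resemble phases}

We treat the lower bounds in Theorems~\ref{thm:main} and \ref{thm:low} together.
\begin{itemize}
\item In \emph{Case 1}, (P) holds and $\l_v$, $m$, $U$ are as in Section~\ref{sec:results}.
\item In \emph{Case 2}, we set $\l_v=\delta_v$, $m=1$ and $U=V$.
\end{itemize}
In both cases $\l_v$ has mean $mv$. Rotating in the plane of $v$ and $v'$ shows that $\dist(\l_v,\l_{v'})\le|v-v'|$. Define the \emph{defect} of a set $B$ by
\[
\df(B)=\min_{v\in S}\dist(\emp_B,\l_v).
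\]
In Case 1, let $\omega(\ell)=\mu_v[\dist(\emp_Q,\l_v)]$ for a cube $Q$ of side $\ell$. This does not depend on $v$, and it tends to zero by the ergodic theorem.

\begin{proposition}\label{prop:cg}
Let $K,\gamma>0$. In Case 2, suppose that $\b\ge\b_0(K,\gamma)$. There is $c_*>0$ with the following property. Let $\eps$ be small, let $L$ be the largest power of two not exceeding $c_*\eps^{-1/2}$, and let $k$ be a multiple of $2L$. Then
\[
\Ent(\nu|\mu_k)\le K\eps N\quad\Longrightarrow\quad\nu\Big[\avg_B\df(B)\Big]\le\gamma.
\]
Moreover, for each $u\in S$ there is a phase whose single-spin law is within distance $\gamma$ of $\l_u$.
\end{proposition}
\begin{proof}
Suppose that a cube $B'$ is tiled by cubes $Q$. Let $v_Q$ attain the minimum in $\df(Q)$, and let $v$ be a point of $S$ nearest to $M_{B'}/m$. Then
\[
m|v_Q-v|\le2|mv_Q-M_{B'}|\le2\df(Q)+2|M_Q-M_{B'}|.
\]
As $\emp_{B'}$ is the average of the $\emp_Q$, it follows that
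\begin{equation}\label{defect}
\df(B')\le\frac3m\avg_{Q\subset B'}\big[\df(Q)+|M_Q-M_{B'}|\big].
\end{equation}

Consider Case 1 and fix a power of two $\ell$. Averaging $\nu$ over shifts does not increase its entropy. So by Lemma~\ref{lem:gibbs} and compactness, the mean of $\nu[\df(Q)]$ over all cubes of side $\ell$ is at most $\omega(\ell)+o(1)$ as $\eps\to0$, uniformly in $k$ and $\nu$. Hence, for some $z\in\{0,\dots,\ell-1\}^d$, the same bound holds for the mean over the tiling shifted by $z$. Apply \eqref{defect} and Lemma~\ref{lem:two} to the shifted blocks $B'=B+z$, and note that $\dist(\emp_B,\emp_{B+z})\le C\ell/L$. We obtain
\[
\nu\Big[\avg_B\df(B)\Big]\le C\Big(\omega(\ell)+\sqrt{c_*^2K+\ell^{2-d}}\Big)+o(1).
\]
Take $\ell$ large and $c_*$ small. The last assertion holds with the phase $\mu_u$.

In Case 2 take $\ell=1$ and $c_*=1$. Single sites have no defect, so \eqref{defect} and Lemma~\ref{lem:two} give the bound $C\sqrt{(K+1)/\b}$, with $C$ depending only on $d,n$. This is at most $\gamma$ for large $\b$.

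For the last assertion, Lemma~\ref{lem:two} with $\nu=\mu_k$ and $\ell=1$ reads $\mu_k(1-|M_B|^2)\le C/\b$. Let $k\to\infty$ along powers of two, and then let $L\to\infty$. By the ergodic theorem, some phase has a mean spin of squared length at least $1-C/\b$. Rotate it so that the mean points along $u$. Then $|\s_0-u|^2$ has expectation at most $2C/\b$.
\end{proof}

\section{The restricted ensemble}\label{sec:restricted}

\subsection{Definition of $\pi$}

Let $u$ be a strict local maximum of $U$, in Case 1 or Case 2, and let $\eta>0$. Choose $r\in(0,m\eta/4]$ such that $U(v)<U(u)$ whenever $0<m|v-u|\le2r$. Choose a smooth function $w:\RR^n\to[0,\infty)$ that vanishes within distance $r$ of $mu$ and equals $2\|V\|+1$ beyond distance $2r$.

The function $v\mapsto U(v)-w(mv)$ is maximal only at $u$. So there is $\zeta\in(0,1]$ such that it is at most $U(u)-2\zeta$ when $m|v-u|\ge r/2$. Call a block $B$ \emph{bad} if $|M_B-mu|\ge r$. We claim that
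\begin{equation}\label{gap}
V_B-w(M_B)\le U(u)-2\zeta\,1_{\{B\text{ is bad}\}}+C_1\df(B),
\end{equation}
where $C_1$ depends only on $V,w,r,\zeta$. Indeed, if $v$ attains the minimum in $\df(B)$, the left-hand side is at most $U(v)-w(mv)+C\df(B)$. If $B$ is bad, then either $m|v-u|\ge r/2$ or $\df(B)\ge r/2$.

Let $K=2\|V\|+2$, and choose $\gamma\in(0,r)$ such that
\[
C_1\gamma\le\zeta/2,\qquad\mathrm{Lip}(V)\,\gamma\le\zeta/4,\qquad(1+1/m)\gamma\le\eta/4.
\]
In Case 2 these choices do not involve $\b$, and we assume that $\b\ge\b_0(K,\gamma)$. Take $L$ from Proposition~\ref{prop:cg}, and let $k\ge\eps^{-2}$ be a multiple of $2L$. The \emph{restricted ensemble} $\pi$ is the Gibbs measure on $\TT_k$ with Hamiltonian $H+W$, where
\[
W=\eps L^d\sum_Bw(M_B).
\]

\subsection{Bad blocks are rare}

\begin{proposition}\label{prop:rare}
Let $p=\exp(-\zeta\eps L^d)$. For small $\eps$, uniformly in $k$, every block $B$ satisfies
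\[
\pi(B\text{ is bad})\le p\qquad\text{and}\qquad\pi[\dist(\emp_B,\l_u)]\le\eta/2+2p.
\]
\end{proposition}
\begin{proof}
For a probability measure $\nu$ let
\[
\Psi(\nu)=\eps\,\nu\Big[\avg_B\big(V_B-w(M_B)\big)\Big]-\frac{\Ent(\nu|\mu_k)}N.
\]
Then $\Psi(\nu)=\Psi(\pi)-\Ent(\nu|\pi)/N$. So $\pi$ maximizes $\Psi$, and for any event $E$ of positive probability,
\begin{equation}\label{cond}
N^{-1}\log\pi(E)=\Psi(\pi(\,\cdot\,|E))-\Psi(\pi).
\end{equation}

Let $\mu$ be the phase provided by Proposition~\ref{prop:cg}. It satisfies $\mu(V(\s_0))\ge U(u)-\zeta/4$. Its mean spin is within $\gamma<r$ of $mu$, so $\mu[w(M_B)]\to0$ as $L\to\infty$. Test $\Psi$ with the restriction of $\mu$ to $\{0,\dots,k-1\}^d$. As in \eqref{bdry}, its entropy per site is at most $C/k=o(\eps)$. Hence
\begin{equation}\label{lower}
\Psi(\pi)\ge\eps\,(U(u)-\zeta/2).
\end{equation}

If $\Ent(\nu|\mu_k)>K\eps N$ then $\Psi(\nu)\le\eps(U(u)-2)$. In particular $\Ent(\pi|\mu_k)\le K\eps N$.

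Let $E$ be the event that all blocks are bad, and put $\nu=\pi(\,\cdot\,|E)$. If the entropy of $\nu$ is at most $K\eps N$, then \eqref{gap} and Proposition~\ref{prop:cg} give
\[
\Psi(\nu)\le\eps\,(U(u)-3\zeta/2).
\]
If the entropy is larger, this holds by the previous paragraph. With \eqref{cond} and \eqref{lower} we get $\pi(E)\le e^{-\zeta\eps N}$. The first claim follows from \eqref{chess}.

If $B$ is not bad and $v$ attains the minimum in $\df(B)$, then $m|v-u|\le\df(B)+r$. So $\dist(\emp_B,\l_u)\le(1+1/m)\df(B)+r/m$. All blocks have the same law under $\pi$, and Proposition~\ref{prop:cg} gives the second claim.
\end{proof}

\subsection{Removing the restriction}

\begin{proposition}\label{prop:long}
There is $c>0$ such that $\sT_\eps(\l_u,\eta)\ge\exp(c\,\eps^{-(d-2)/2})$ for all small $\eps$.
\end{proposition}
\begin{proof}
Let $T=p^{-1/(2d+2)}$. Since $L\ge c_*\eps^{-1/2}/2$, we have $\log T\ge c\,\eps^{-(d-2)/2}$, and $L\le T$ for small $\eps$. Let $B$ be the block containing the origin. Let $\L$ be the set of sites within distance $C'T$ of $B$, for a large constant $C'$, and take $k$ much larger than $T$.

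Start three processes on $\TT_k$ from the same sample of $\pi$, with the same Brownian motions. The process $\s^1$ solves \eqref{sde} with the extra drift $-\nabla_xW$ at every site, so it is stationary. The process $\s^2$ has the extra drift only at sites outside $\L$. The process $\s^3$ is the true dynamics.

The drift $\nabla_xW$ is bounded, and it vanishes unless the block of $x$ is bad. By Girsanov's theorem and Proposition~\ref{prop:rare}, the entropy of the law of $\s^1$ relative to that of $\s^2$, on the time interval $[0,T]$, is
\[
\frac14\int_0^T\sum_{x\in\L}\EE|\nabla_xW(\s^1(t))|^2\dd t\le CT^{d+1}p=C\sqrt p.
\]
So their total variation distance tends to zero with $\eps$. The processes $\s^2$ and $\s^3$ both solve \eqref{sde} in $\L$. If $C'$ is large, Lemma~\ref{lem:speed} shows that $\EE|\s^2_x(t)-\s^3_x(t)|^2\to0$, uniformly over $x\in B$, $t\le T$ and $k$.

By Proposition~\ref{prop:rare}, for small $\eps$ and all $t\le T$, the law of $\s^3_x(t)$ at a uniformly chosen $x\in B$ is therefore within distance $\eta$ of $\l_u$. This is the single-spin law of the dynamics started from the shift average of $\pi$. Let $\nu$ be a local limit of these shift averages as $k\to\infty$. Then $\dist(\l^\nu_t,\l_u)\le\eta$ for all $t\le T$.
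\end{proof}

\section{Rotations and droplets}\label{sec:rot}

In this section the model may be dilute, unless (P) is assumed. Fix a translation invariant $\nu$ and $T\ge2$. Start the dynamics on $\TT_k$ from $\nu^{(k)}$, and let $\PP$ and $f$ be as in Lemma~\ref{lem:fisher}. Let $\l$ be the law of $\s_0$ under $\PP$. It converges to $\bar\l^\nu_T$ as $k\to\infty$, so it is enough to prove bounds on $\l$ for large $k$.

\subsection{Rotating the spins}

Let $A\in\mathfrak A$ and $\phi:\TT_k\to\RR$. The flow
\[
R_s\s=(e^{s\phi_xA}\s_x)_{x\in\TT_k}
\]
preserves the uniform measure. Let $X$ be the vector field that generates it, and put
\[
\Xi=X\log f,\qquad\sD=\sum_{\{x,y\}}(\phi_x-\phi_y)^2,\qquad Y=-\b\sum_{\{x,y\}}J_{xy}(\phi_y-\phi_x)\,\s_x\cdot A\s_y.
\]
By Lemma~\ref{lem:fisher} and Minkowski's inequality,
\begin{equation}\label{Xi}
\EE\,\Xi^2\le\frac CT\Big(\sum_x|\phi_x|\Big)^2.
\end{equation}
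The mean of $J_{xy}\,\s_x\cdot A\s_y$ depends only on $y-x$, so the sum defining $\EE Y$ telescopes. Thus
\begin{equation}\label{XH}
XH=Y-\eps\sum_x\phi_xD_AV(\s_x),\qquad\EE Y=0.
\end{equation}
Along the flow, $\s_x\cdot\s_y$ becomes $\s_x\cdot e^{s(\phi_y-\phi_x)A}\s_y$. So the second derivative of the exchange energy is at most $\b\sD$, and
\begin{equation}\label{taylor}
H(R_s\s)-H(\s)\le sY+\frac{\b s^2}2\sD-\eps\sum_x\big[V(e^{s\phi_xA}\s_x)-V(\s_x)\big].
\end{equation}

\begin{lemma}\label{lem:ward}
For every smooth function $F$,
\begin{equation}\label{ibp}
\EE[XF]=\EE[F\,(XH-\Xi)].
\end{equation}
Moreover,
\begin{equation}\label{bog}
\frac12\EE[(XH)^2]+\eps\,\l(D_A^2V)\sum_x\phi_x^2\le\b\sD+\frac12\EE\,\Xi^2.
\end{equation}
\end{lemma}
\begin{proof}
The integral of $X(Ffe^{-H})$ against the uniform measure is zero, which is \eqref{ibp}. Taking $F=XH$ gives $\EE[X^2H]\ge\frac12\EE[(XH)^2]-\frac12\EE\,\Xi^2$. Finally, $X^2H\le\b\sD-\eps\sum_x\phi_x^2D_A^2V(\s_x)$.
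\end{proof}

The next lemma says that, after a long time, the system is unlikely to sit where a rotation could lower its energy at a moderate cost.

\begin{lemma}\label{lem:droplet}
Let $\sA$ be an event, possibly depending on $J$, on which
\[
\max_{0\le s\le1}H(R_s\s)-H(\s)\le b_1\qquad\text{and}\qquad H(R_1\s)-H(\s)\le-b_2.
\]
Then $\PP(\sA)^{1/2}\le e^{-b_2/2}+\frac12e^{b_1/2}(\EE\,\Xi^2)^{1/2}$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|_2$ be the $L^2$ norm for the measure under which $J$ has its usual law and $\s\sim\mu_k^{\eps,J}$. Let $q=\sqrt f$, so that $\|q\|_2=1$, $\|q1_\sA\|_2^2=\PP(\sA)$ and $\|Xq\|_2^2=\frac14\EE\,\Xi^2$. Then
\[
\|q1_\sA\|_2\le\|(q\circ R_1)1_\sA\|_2+\int_0^1\|((Xq)\circ R_s)1_\sA\|_2\dd s.
\]
If $H\circ R_s-H\le b$ on $\sA$, a change of variables gives $\|(F\circ R_s)1_\sA\|_2\le e^{b/2}\|F\|_2$ for every $F$. Apply this to each term.
\end{proof}

\subsection{Small rotations}

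\begin{proof}[Proof of Theorem~\ref{thm:general}(i)]
Take $\phi=1_{\{0\}}$ and $F=1$ in \eqref{ibp}. By \eqref{Xi} and \eqref{XH},
\[
|\l(D_AV)|\le\frac C{\eps\sqrt T}.
\]
Next take $\phi_x=(1-\|x\|_\infty/L)_+$. Then $\sD\le CL^{d-2}$, while $\sum\phi_x$ and $\sum\phi_x^2$ have order $L^d$. By \eqref{Xi} and \eqref{bog},
\[
\l(D_A^2V)\le\frac C{\eps L^2}+\frac{CL^d}{\eps T}.
\]
Choose $L$ to be a large multiple of $\eps^{-1/2}$. Both bounds are then at most $\eta$ once $T$ exceeds a large multiple of $\eps^{-1-d/2}$.
\end{proof}

\subsection{Large rotations}

\begin{proof}[Proof of Theorem~\ref{thm:general}(ii)]
Constants may depend on $\eta$. Suppose that $\l(V\circ g)-\l(V)>\eta$ for some $g\in SO(n)$. Write $g=e^{\pi A}$ with $A\in\mathfrak A$; in this proof $\pi$ is the number.

Let $\phi$ equal $\pi$ on a cube of side $L$ and decrease linearly to zero over a surrounding layer of width $\lceil aL\rceil$. Put $b=\eps L^d$ and
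\[
Z=\eps\sum_x\big[V(e^{\phi_xA}\s_x)-V(\s_x)\big]-Y.
\]
By \eqref{XH}, we can fix $a>0$ so small that $\EE Z\ge\eta b/2$. Since $\sD\le CL^{d-2}$, we can then take $L$ to be such a large multiple of $\eps^{-1/2}$ that $\b\sD\le\eta b/4$. Thus $b$ has order $\eps^{-(d-2)/2}$.

We may assume that $T\ge L^{2d}$. Then \eqref{Xi} and \eqref{bog} give $\EE[(XH)^2]\le Cb$. By \eqref{XH}, both $\EE Y^2$ and $\EE Z^2$ are at most $Cb^2$. The Paley--Zygmund inequality gives $\PP(Z\ge\eta b/4)\ge c$. By Chebyshev's inequality, for large $C'$ the event
\[
\sA=\{Z\ge\eta b/4,\ |Y|\le C'b\}
\]
has probability at least $c/2$. By \eqref{taylor}, Lemma~\ref{lem:droplet} applies with $b_1=Cb$ and $b_2=\eta b/8$. Hence
\[
\sqrt{c/2}\le e^{-\eta b/16}+CL^de^{Cb/2}\,T^{-1/2}.
\]
For small $\eps$ this forces $T\le\exp(C\eps^{-(d-2)/2})$.
\end{proof}

\subsection{The critical droplet}

When the system is known to be close to a phase, the energy along the rotation can be computed to leading order.

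\begin{proposition}\label{prop:barrier}
Assume \textup{(P)}. Suppose that $\nabla U(u)=0$ and $\Gamma(u)<\Gamma'<\infty$. If $\eta$ is small enough, then $\sT_\eps(\l_u,\eta)\le\exp(\Gamma'\eps^{-(d-2)/2})$ for all small $\eps$.
\end{proposition}
\begin{proof}
Fix $A$ and $\psi$ with $\sE_A(\psi)<0$ and $\max_s\sE_A(s\psi)<\Gamma'$. Constants may depend on $\psi$, but not on $\eta$ or on the integer $\ell$ below. Let $b=\eps^{-(d-2)/2}$ and $T=e^{\Gamma'b}$.

Suppose that $\sT_\eps(\l_u,\eta)>T$ along a sequence $\eps\to0$. For each such $\eps$ there is $\nu$ with $\dist(\bar\l^\nu_T,\l_u)\le\eta$. Choose $k\ge\eps^{-2}$ so large that $\dist(\l,\l_u)\le2\eta$.

We first identify the local behavior of $\PP$. Let $\PP^*$ be a local limit of $\PP$ as $\eps\to0$. Let $H_x=-\b\sum_{y\sim x}\s_x\cdot\s_y$. Let $X$ be the generator of a rotation of the single spin $\s_x$, and let $F$ be smooth and local. Apply \eqref{ibp} to $Fe^{H_x}$, and use \eqref{Xi}. In the limit we get $\EE^*[e^{H_x}XF]=0$. So the measure $e^{H_x}\PP^*$ is invariant under rotations of $\s_x$, which is the single-site DLR equation.

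Thus $\PP^*=\int\mu_v\,\rho(\mathrm dv)$ for some probability measure $\rho$. Its mean spin is within $2\eta$ of $mu$, so $\int|v-u|^2\rho(\mathrm dv)\le4\eta/m$. For a cube $Q$ of side $\ell$, it follows that
\begin{equation}\label{local}
\limsup_{\eps\to0}\EE[\dist(\emp_Q,\l_u)]\le\omega(\ell)+C\sqrt\eta.
\end{equation}

Now let $\phi_x=\psi(\sqrt\eps\,x)$, so that $\sD=b\,(\int|\nabla\psi|^2+o(1))$. Let
\[
\Theta=\eps^{d/2}\sum_{x:\,\phi_x\ne0}\dist(\emp_{Q+x},\l_u),
\]
where $Q$ contains the origin. Let $F(a,\s)$ be Lipschitz on $[-\|\psi\|,\|\psi\|]\times S$, with $F(0,\cdot)=0$. On $Q+x$, the function $\phi$ differs from $\phi_x$ by at most $C\ell\sqrt\eps$. Averaging over the cubes $Q+x$ therefore gives
\begin{equation}\label{riemann}
\eps\sum_xF(\phi_x,\s_x)=b\Big[\int\l_u\big(F(\psi(y),\cdot)\big)\dd y+O(\Theta)+o(1)\Big],
\end{equation}
with errors that depend on $F$ only through its Lipschitz constant.

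Apply \eqref{riemann} with $F(a,\s)=aD_AV(\s)$. Since $\nabla U(u)=0$ we have $\l_u(D_AV)=0$, and so \eqref{XH} gives $Y=XH+b\,[O(\Theta)+o(1)]$. Apply it again with $F(a,\s)=V(e^{saA}\s)-V(\s)$, and substitute into \eqref{taylor}. Uniformly over $s\in[0,1]$,
\[
H(R_s\s)-H(\s)\le|XH|+b\,\big[\sE_A(s\psi)+C\Theta+o(1)\big].
\]

By \eqref{Xi} and \eqref{bog}, $\EE[(XH)^2]\le Cb$. By \eqref{local} and Markov's inequality, there is an event $\sA$ of probability at least $1/2$ on which
\[
|XH|\le C\sqrt b\qquad\text{and}\qquad\Theta\le C(\omega(\ell)+\sqrt\eta).
\]
Take $\ell$ large and $\eta$ small. Then Lemma~\ref{lem:droplet} applies with $b_2=cb$ and $b_1=\Gamma''b$, for some $\Gamma''<\Gamma'$. With \eqref{Xi} it gives
\[
2^{-1/2}\le e^{-cb/2}+C\eps^{-d/2}e^{-(\Gamma'-\Gamma'')b/2}.
\]
The right-hand side tends to zero, a contradiction.
\end{proof}

\section{Lifetimes and the spinodal}\label{sec:proofs}

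\subsection{Lifetimes}

By convexity, if $\sT_\eps(\l,\eta)>T\ge2$ then $\dist(\bar\l^\nu_T,\l)\le\eta$ for some $\nu$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is Proposition~\ref{prop:long} in Case 1.

The lower bound in part (iii) is Lemma~\ref{lem:slow}. For the upper bound, note that each great circle through $u$ has the form $s\mapsto e^{sA}u$ with $A\in\mathfrak A$. The first two derivatives of $U$ along it, at $s=0$, are $\l_u(D_AV)$ and $\l_u(D_A^2V)$. If $u$ is unstable, then for some $A$ the first is non-zero or the second is positive. The functions $D_AV$ and $D_A^2V$ are Lipschitz. So for small $\eta$, Theorem~\ref{thm:general}(i), applied with a small enough tolerance, prevents $\bar\l^\nu_T$ from lying within $\eta$ of $\l_u$ when $T=C\eps^{-1-d/2}$.

Part (ii) is Proposition~\ref{prop:barrier} if $\nabla U(u)=0$. Otherwise it follows from part (iii), since $\Gamma'>0$.
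\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Choose $g\in SO(n)$ with $V(gu)>V(u)$. If $\eta$ is small, in a way that depends only on $V$ and $u$, then every $\l$ within $\eta$ of $\delta_u$ satisfies
\[
\l(V\circ g)-\l(V)\ge\tfrac12\big(V(gu)-V(u)\big).
\]
The upper bound follows from Theorem~\ref{thm:general}(ii), for every $\b$. The lower bound is Proposition~\ref{prop:long} in Case 2.
\end{proof}

\subsection{The coercive field}

\begin{proof}[Proof of Corollary~\ref{cor:SW}]
The phase $\mu_{e_1}$ is the limit of the finite volume measures with boundary angles zero. It therefore satisfies Ginibre's inequalities \cite{Ginibre}: cosines of integer combinations of the angles have non-negative means and covariances, and their means increase with the couplings. For any site $y$, translation invariance gives
\[
m_2=\mu_{e_1}[\cos(\theta_0+\theta_y)\cos(\theta_0-\theta_y)]\ge\mu_{e_1}[\cos(\theta_0+\theta_y)]\;\mu_{e_1}[\cos(\theta_0-\theta_y)].
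\]
The last factor is positive, by comparison with a single path from $0$ to $y$. By ergodicity, the average of the other factor over $y$ in a large box tends to $m^2$. So $m_2>0$.

The phase $\mu_{e_1}$ is invariant under $\theta\mapsto-\theta$. Parametrizing $S$ by the angle $\alpha$, we get $U(\alpha)=mh\cos\alpha+\kappa m_2\cos2\alpha$. Hence $U(0)>U(\pi)$, and
\begin{equation}\label{Upi}
U(\pi)-U(\pi+\alpha)=m(h_{\rm c}-h)(1-\cos\alpha)-2\kappa m_2(1-\cos\alpha)^2.
\end{equation}
So $-e_1$ is a strict, non-global, local maximum if $h<h_{\rm c}$, and it is unstable if $h>h_{\rm c}$. Parts (i) and (ii) follow from Theorem~\ref{thm:main}.

For part (iii), let $\tau=h_{\rm c}-h>0$. For $|\alpha|\le\pi$, \eqref{Upi} is at most $m\tau\alpha^2/2-c\alpha^4$. Let $A$ be the generator of planar rotations and take $\psi(y)=\sqrt\tau\,\psi_0(\sqrt\tau\,y)$. For small $\tau$,
\[
\sE_A(s\psi)\le\tau^{2-d/2}\int\Big[\frac{s^2}2\big(\b|\nabla\psi_0|^2+m\psi_0^2\big)-cs^4\psi_0^4\Big]\dd y.
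\]
Fix $\psi_0$ to be a bump function of such large amplitude that the integral is negative at $s=1$. Then $\Gamma(-e_1)\le C\tau^{2-d/2}$, which is $C\sqrt\tau$ when $d=3$.
\end{proof}

\end{document}
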